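\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lmm}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{eg}[thm]{Example}
\def\C{\mathbb C}\def\Q{\mathbb Q}\def\Z{\mathbb Z}\def\P{\mathbb P}
\def\K{\mathbb K}\def\bY{\mathbb Y}\def\h{\hbar}\def\la{\lambda}\def\ze{\zeta}
\def\cD{\mathcal D}\def\cG{\mathcal G}\def\cH{\mathcal H}\def\cM{\mathcal M}
\def\cN{\mathcal N}\def\cO{\mathcal O}\def\cS{\mathcal S}\def\cT{\mathcal T}
\def\cV{\mathcal V}\def\cX{\mathcal X}\def\cY{\mathcal Y}\def\cZ{\mathcal Z}
\def\fr{\mathfrak r}\def\fu{\mathfrak u}\def\M{\overline{\mathfrak M}}
\def\ov{\overline}\def\lr#1{\langle#1\rangle}
\def\vol{\operatorname{vol}}\def\ev{\operatorname{ev}}\def\vir{\mathrm{vir}}

\begin{document}
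\title{Two-Point Gromov-Witten Formulas\\ for Spherical Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We extend Popa's formulas for the genus~0 two-point twisted Gromov-Witten invariants of toric manifolds to spherical manifolds. For every spherical manifold with nef anticanonical class, we express the equivariant $J$-function at the extremal fixed points through the $J$-function of a flag manifold. This gives a closed formula for the quantum period of every Fano spherical manifold. When divisor classes separate the fixed points, we obtain all two-point descendant invariants, twisted by any split concavex bundle satisfying Popa's semi-positivity assumption. This case includes complete quadrics, horospherical manifolds, and compactifications of reductive groups.
\end{abstract}

\tableofcontents

\section{Introduction}

The genus~0 Gromov-Witten (GW) invariants of a toric manifold are governed by a hypergeometric series \cite{Gi2}. Popa \cite{Po} showed that, under a semi-positivity assumption, explicit transforms of this series give all two-point descendant invariants twisted by a split concavex bundle. Toric manifolds are the abelian case of \textsf{spherical manifolds}. These are the smooth projective varieties with an action of a connected reductive group $G$ such that a Borel subgroup $B$ has a dense orbit. In this paper we find the series that replaces the hypergeometric one for spherical manifolds and deduce two-point formulas from it.

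Let $X$ be a smooth projective variety and $\Lambda\subset H_2(X;\Z)$ the set of integral classes in its cone of curves. We write $c_1(d)=\lr{c_1(X),d}$. Let $\M_{0,m}(X,d)$ be the space of stable maps, with evaluation maps $\ev_i$, cotangent classes $\psi_i$, universal curve $\pi$, and universal map $f$. Let
\begin{equation}\label{E_e}
E=E^+\oplus E^-,\qquad E^{\pm}=\bigoplus_iL_i^{\pm},
\end{equation}
where the line bundles $L_i^+$ are nef and the duals of the $L_i^-$ are ample. Put
$$\cV_E=\pi_*f^*E^+\oplus R^1\pi_*f^*E^-,\qquad
\nu_E(d)=c_1(d)-\sum_iL_i^+\!\cdot d+\sum_iL_i^-\!\cdot d.$$
The twisted two-point invariants are
\begin{equation}\label{GW_e}
\lr{\psi^{a_1}\eta_1,\psi^{a_2}\eta_2}_{d,E}
=\int_{[\M_{0,2}(X,d)]^{\vir}}\psi_1^{a_1}\psi_2^{a_2}\,\ev_1^*\eta_1\,\ev_2^*\eta_2\,e(\cV_E).
\end{equation}
For $E=E^+$ they are invariants of the complete intersection cut out by a transverse section of~$E$.

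For toric $X$ with $\nu_E\ge0$ on $\Lambda$, the numbers \eqref{GW_e} are computed in \cite[Theorems~1.2,~3.5]{Po}. A procedure for passing from one point to two also appears in \cite{GT}. The big $I$-functions of \cite{CK} remove the positivity assumption in the toric case. One-point formulas are known for flag manifolds \cite{Ki,Bra}, toric bundles \cite{Bro}, and partial flag bundles \cite{CKo}. Quantum Chevalley formulas for horospherical manifolds of Picard rank one are obtained in \cite{GPPS}. Localization graph sums apply when there are finitely many invariant curves \cite{HM}, which already fails for complete conics. We know of no earlier mirror formula for general spherical manifolds.

\subsection{Some results}

Let $X$ be a spherical manifold and $\cD$ the finite set of its $B$-stable prime divisors. Section~\ref{dfn_sec} attaches to $X$ a flag manifold $Z$. It also attaches to each $D\in\cD$ a nef class $\omega_D\in H^2(Z)$ and a number $c_D\in\{0,1,2\}$. Let
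$$N_0^X=1,\qquad N^X_d=\int_{[\M_{0,1}(X,d)]^{\vir}}\psi^{c_1(d)-2}\ev^*[\mathrm{pt}]\quad(d\ne0),$$
where the integral is $0$ if $c_1(d)<2$. Throughout, $0^0=1$, and $c^k/k!=0$ if $k<0$.

\begin{thm}\label{period_thm}
If $X$ is a Fano spherical manifold, then
$$N^X_d=\sum_{\beta}N^Z_\beta\prod_{D\in\cD}\frac{c_D^{k_D}}{k_D!},
\qquad k_D=D\cdot d-\omega_D\cdot\beta,$$
where $\beta$ runs over the effective curve classes of $Z$.
\end{thm}

The main results are the equivariant Theorems~\ref{one_thm} and~\ref{two_thm}. The first computes the $J$-function of any spherical manifold with $c_1$ nef at its extremal fixed points. The second computes all the numbers \eqref{GW_e} if $\nu_E\ge0$ and divisor classes separate the fixed points. There is no restriction on the open $G$-orbit, and its compactification need not be toroidal. For $G$ a torus, $Z$ is a point and we recover the formulas of \cite{Gi2,Po}.

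\begin{rmk}
For the space of complete conics, Theorem~\ref{period_thm} and Example~\ref{conics_eg} give
$$N_{(d_1,d_2)}=\frac1{(2d_1-d_2)!\,(2d_2-d_1)!}
\sum_{0\le 2i\le d_1,d_2}\frac1{i!^2}\prod_{j=1}^2\frac{(2d_j-2i)!}{(d_j-2i)!\,(d_j-i)!\,d_j!}.$$
Thus $N_{(1,1)}=4$, the degree of the Veronese surface. The values $N_{(1,2)}=1$ and $N_{(2,4)}=1/64$ agree with those of $\P^5$ in degrees 1 and~2.
\end{rmk}

\begin{rmk}
Two hypotheses remain, and formulas of the present shape need both. Theorem~\ref{one_thm} fails for the Hirzebruch surface $\mathbb F_3$, whose $c_1$ is not nef and whose hypergeometric series contains positive powers of $\h$. If divisors do not separate the fixed points, they do not generate the localized equivariant cohomology, so differentiating a one-point series cannot produce all insertions. In that case we prove only the one-point theorem.
\end{rmk}

\subsection{Outline of the paper}

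Section~\ref{overview_sec} collects the facts about spherical manifolds that we use. Section~\ref{formulas_sec} constructs the explicit series and states the equivariant theorems. Section~\ref{outline_sec} describes the method, and the rest of Section~\ref{pfs_sec} contains the proofs.

\section{Overview of spherical manifolds}\label{overview_sec}

\subsection{Charts and divisors}\label{dfn_sec}

We may assume that $G$ is the product of a torus and a simply connected group. Fix a maximal torus $T\subset B$. The open $B$-orbit is $X^\circ=X-\bigcup_{D\in\cD}D$. The $G$-stable members of $\cD$ are the \textsf{boundary divisors}, and the others are the \textsf{colors}. Let $P\supset B$ be the stabilizer of $X^\circ$, $U$ its unipotent radical, and $\fu=\operatorname{Lie}U$. We write $\alpha\in\fu$ for the roots of $U$. We use three standard facts; see \cite{Ti} for a general account.

\begin{enumerate}
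\item[(F1)] \cite{BLV} Let $s$ be a section of a linearized line bundle on a $G$-variety such that $\C s$ has stabilizer~$P$. Then $\{s\ne0\}\cong U\times Y$ for a closed subvariety $Y$ stable under the Levi subgroup of $P$ containing~$T$. For the complement of the colors in $X$, the derived group of this Levi subgroup acts trivially on $Y$, and $Y$ is a toric variety for a quotient $A=T/T_0$.
\end{enumerate}
Fix $x_0$ in the open orbit of this toric variety. Each $x\in X^\circ$ is uniquely $u(x)a(x)x_0$ with $u(x)\in U$ and $a(x)\in A$. Each $D\in\cD$ defines a cocharacter $\rho_D$ of $A$ by $\lr{\chi,\rho_D}=\operatorname{ord}_D(\chi\circ a)$.
\begin{enumerate}
\item[(F2)] \cite{Lu} Each color $D$ is moved by some minimal parabolic subgroup $P_\alpha\supset B$. It then meets $P_\alpha x_0=P_\alpha/S$ in one $B$-orbit. The image of $S$ in the automorphism group of $B\backslash P_\alpha\cong\P^1$ is a maximal torus (type $a$), or its normalizer (type $2a$), or contains a non-trivial unipotent element (type $b$). The type depends only on $D$.
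\item[(F3)] \cite{Br,Lu} Let $\fr=\fu\oplus\mathfrak a$, where $\mathfrak a$ is a complement to $\operatorname{Lie}T_0$ in $\operatorname{Lie}T$. The determinant of $\fr\otimes\cO_X\to TX$ is a $B$-eigenvector with divisor $\sum m_DD$, where $m_D$ is as in the table below.
\end{enumerate}

The group $\operatorname{Pic}X$ is free, so we can linearize all line bundles compatibly with tensor products. Let $s_D$ be the canonical section of $\cO(D)$ and $V_D$ the dual of the simple $G$-module that it generates. Let $e_D\in V_D$ be the lowest weight vector with $s_D(e_D)=1$. Define
$$o=([e_D])_D,\qquad Z=G\cdot o\cong G/P^-\subset\prod_D\P(V_D),$$
and let $\omega_D$ be the hyperplane class of $\P(V_D)$. Comparing weights in (F3) gives
\begin{equation}\label{c1Z_e}
c_1(Z)=\sum_Dm_D\omega_D.
\end{equation}
The table lists $m_D$ and $\omega_D$ and defines $c_D$. Here $\varpi_D$ is the sum of the fundamental weights of the simple roots $\alpha$ such that $P_\alpha$ moves $D$.
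$$\begin{array}{c|cccc}
&\text{boundary}&\text{type }a&\text{type }2a&\text{type }b\\\hline
m_D&1&1&1&\ge2\\
\omega_D&0&\varpi_D&2\varpi_D&\varpi_D\\
c_D&1&1&2&0
\end{array}$$

\subsection{Torus action and equivariant notation}

The fixed set $X^T$ is finite, since there are finitely many $G$-orbits. We regard $H_T^*(\mathrm{pt})$ as the polynomials in $\la\in\operatorname{Lie}T$. For $p\in X^T$, we write $w\in T_pX$ for the tangent weights, with multiplicity. Let $u_D(p)$ be the restriction to $p$ of the equivariant class of $D$.

Let $\Xi_p$ be the set of regular dominant cocharacters $\xi$ with $\lr{w,\xi}>0$ for all $w\in T_pX$. We call $p$ \textsf{extremal} if $\Xi_p\ne\emptyset$. In this case $\Xi_p$ is the set of lattice points in an open cone, so it is Zariski dense. Extremal points exist: take the fixed point in the open Bia{\l}ynicki-Birula cell of a generic dominant cocharacter.

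We say that \textsf{divisors separate the fixed points} if some $H\in H^2_T(X)$ has pairwise distinct restrictions $H(p)$, $p\in X^T$. We can then choose $H$ ample.

\subsection{Examples}

\begin{eg}
Suppose all fixed points lie on closed $G$-orbits. This holds for horospherical manifolds and for smooth projective equivariant compactifications of reductive groups \cite{Re}. Then divisors separate the fixed points. Indeed, an ample class separates the fixed points of each closed orbit. Distinct closed orbits give distinct Weyl group orbits of weights, because the spaces of sections on $X$ are multiplicity-free.
\end{eg}

\begin{eg}
For complete quadrics in $\P^{n-1}$, $Z$ is the full flag manifold of $SL_n$ and all colors have type $2a$. The fixed points correspond to ordered partitions of $\{1,\dots,n\}$ into blocks of size 1 or~2. The weights of the exterior powers of the quadric determine the partition, so divisors separate the fixed points.
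\end{eg}

\section{Explicit Gromov-Witten formulas}\label{formulas_sec}

\subsection{Notation and construction of explicit power series}

For $k\in\Z$, let $(x)_k=\prod_{s\le k}(x+s\h)\big/\prod_{s\le0}(x+s\h)$. For a class $\tau$ of degree at most~2, the notation $Q=qe^\tau$ means $Q^d=q^de^{\tau\cdot d}$. The equivariant $J$-function is
$$J^X(\h,Q)=\sum_{d\in\Lambda}Q^dJ^X_d=1+\sum_{d\ne0}Q^d\ev_*\frac{[\M_{0,1}(X,d)]^{\vir}}{\h(\h-\psi)}.$$
By localization \cite{GP}, the restriction $J^X_{p,d}(\la,\h)$ of $J^X_d$ to $p$ is a homogeneous rational function of degree $-c_1(d)$. Its denominator is a product of factors $\h$ and $w+k\h$, with $w\in T_pX$ and $k>0$.

Our input is $J_\beta\equiv J^Z_{o,\beta}$, which is computed for all $P$ in \cite{Bra}. If $P=B$, it is given by $J_0=1$ and the Toda recursion
\begin{equation}\label{Toda_e}
\big(\h^2(\beta,\beta)+2\h(\la,\beta)\big)J_\beta=\sum_{\alpha\text{ simple}}(\alpha^\vee,\alpha^\vee)J_{\beta-\alpha^\vee}.
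\end{equation}

Consider collections $\cY=(\cY_p)_{p\in X^T}$ of series $\cY_p=\sum_{d\in\Lambda}q^d\cY_{p,d}(\la,\h)$, where $\cY_{p,d}$ is a homogeneous rational function of degree $-c_1(d)$. Fix $p_0\in X^T$. For a cocharacter $\xi$, define $\sigma_p\in H_2(X;\Z)$ by $H\cdot\sigma_p=\lr{H(p)-H(p_0),\xi}$ for all $H\in H^2_T(X)$, and put
\begin{equation}\label{g_e}
g_p=q^{\sigma_p}\,\cY_p(\la+\h\xi,\h,q)\Big/\prod_{w\in T_pX}(w)_{\lr{w,\xi}}.
\end{equation}
The series we need is specified by two conditions.
\begin{enumerate}
\item[(Y1)] For every extremal $p$ and $\xi\in\Xi_p$,
$$\cY_{p,d}(\xi,1)=\frac{\prod_{w\in T_pX}\lr{w,\xi}!}{\prod_{\alpha\in\fu}\lr{\alpha,\xi}!}
\sum_\beta J_\beta(\xi,1)\prod_{D\in\cD}\frac{c_D^{k_D}}{k_D!},\qquad
k_D=\lr{u_D(p),\xi}+D\cdot d-\omega_D\cdot\beta.$$
\item[(Y2)] Let $\xi$ be a cocharacter, $\chi$ a primitive character, and $F$ a component of the fixed locus of $\ker\chi$. Then the series $g_p$, $p\in F^T$, are regular along the hyperplane $\chi=0$ and agree on it. The sum $\sum_{p\in F^T}g_p/e(T_pF)$ is also regular along it.
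\end{enumerate}
The sum in (Y1) is finite because $\sum\omega_D$ is ample. Since $\Xi_p$ is Zariski dense, (Y1) determines $\cY_{p,d}$ by interpolation. If no color passes through $p$, the weights at $p$ are the roots of $U$ and the non-zero $u_D(p)$, by (F1). In this case (Y1) becomes
\begin{equation}\label{toroidal_e}
\cY_{p,d}=\prod_{D\text{ boundary}}\frac1{(u_D(p))_{D\cdot d}}\
\sum_\beta J_\beta\prod_{D\text{ color}}\frac{(c_D/\h)^{D\cdot d-\omega_D\cdot\beta}}{(D\cdot d-\omega_D\cdot\beta)!}.
\end{equation}
For toric $X$ this is Givental's series.

\begin{prp}\label{propagate_prp}
If divisors separate the fixed points, at most one collection $\cY$ satisfies \textnormal{(Y1)} and \textnormal{(Y2)}. Every $\cY_p$ is obtained from any one extremal component by the formulas \eqref{step1_e} and \eqref{step2_e} and interpolation.
\end{prp}

\subsection{Statements}

\begin{thm}\label{one_thm}
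Let $X$ be a spherical manifold with $c_1(X)$ nef. There is a linear combination $\tau_0$ of the equivariant classes of the boundary divisors such that
$$\cY(\h,q)=\sum_{d\in\Lambda}q^d\cY_d\equiv e^{\tau_0/\h}J^X(\h,qe^{\tau_0})$$
satisfies \textnormal{(Y1)} and \textnormal{(Y2)}. The coefficients of $\tau_0$ are power series in the monomials $q^d$ with $d\ne0$ and $c_1(d)=0$. In particular, $J^X=\cY$ if $X$ is Fano.
\end{thm}

Now let $E$ be as in \eqref{E_e} with $\nu_E\ge0$, which implies that $c_1(X)$ is nef. Let an extra $\C^*$ with parameter $\mu$ scale $E$, and let $\ell_i^\pm$ be the equivariant Euler class of $L_i^\pm$. Put
$$E_d=\frac{\prod_i(\ell_i^+)_{L_i^+\cdot d}}{\prod_i(\ell_i^-)_{L_i^-\cdot d}},\qquad
\cY^E=\sum_dq^d\cY_dE_d=I_0(q)\Big(1+\frac{\tau(q)}\h+O(\h^{-2})\Big).$$
By homogeneity, this defines a scalar series $I_0$ and a series $\tau$ of classes of degree at most~2.

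Let $\K=\Q(\la,\mu)$ and $\mathbb H=H_T^*(X)\otimes_{\Q[\la]}\K$. The algebra $\mathbb H$ has a basis of idempotents $1_p$, $p\in X^T$, and a pairing $(\eta_1,\eta_2)=\int_X\eta_1\eta_2\,e(E^+)/e(E^-)$. Suppose $H\in H^2_T(X)$ separates the fixed points. Define a $\K[\h][[\Lambda]]$-linear map from $\mathbb H[\h][[\Lambda]]$ to $\mathbb H((\h^{-1}))[[\Lambda]]$ by
\begin{equation}\label{bY_e}
\bY(1_p)=\sum_{d\ne0}q^d\cY_dE_d\prod_{p'\ne p}\frac{H+(H\cdot d)\h-H(p')}{H(p)-H(p')}.
\end{equation}
Let $\Pi$ discard the negative powers of $\h$.

\begin{thm}\label{two_thm}
Let $X$ be a spherical manifold on which divisors separate the fixed points, and let $\nu_E\ge0$ on $\Lambda$. Put $Q=qe^\tau$ and
\begin{equation}\label{Zp_e}
\cZ_p(\h)=e^{-\tau/\h}(1+\bY)\sum_{m\ge0}(-\Pi\bY)^m1_p.
\end{equation}
Then, for all $\eta_1,\eta_2\in H_T^*(X)$,
\begin{equation}\label{two_e}
(\h_1+\h_2)\sum_{d\ne0}Q^d\Big\langle\frac{\eta_1}{\h_1-\psi},\frac{\eta_2}{\h_2-\psi}\Big\rangle_{d,E}
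=\sum_{p\in X^T}\frac{(\eta_1,\cZ_p(\h_1))\,(\eta_2,\cZ_p(\h_2))}{(1_p,1_p)}-(\eta_1,\eta_2).
\end{equation}
\end{thm}

The sum in \eqref{Zp_e} is finite in each degree. Setting $\la=\mu=0$ in \eqref{two_e} gives the numbers \eqref{GW_e}.

\begin{eg}[\emph{complete conics}]\label{conics_eg}
Set $\h=1$, and let $a,b$ be the simple roots of $SL_3$. If the colors have degrees $d_1,d_2$, the boundary divisors have degrees $2d_1-d_2$ and $2d_2-d_1$. Up to the Weyl group and duality, there are two fixed points. The extremal point $p$ has weights $a,b,a+b,2a,2b$. The other point $p'$ has weights $a,-a,b,a+b,a+2b$. We use the solution of \eqref{Toda_e} and Gauss's summation:
$$J_\beta=\sum_i\frac1{i!\,(a+b)_i\,(\beta_1-i)!\,(a)_{\beta_1}(\beta_2-i)!\,(b)_{\beta_2}},\qquad
\sum_j\frac{2^{k-2j}}{j!\,(a)_j\,(k-2j)!}=\frac{(2a)_{2k}}{k!\,(a)_k(2a)_k}.$$
They turn \eqref{toroidal_e} into $J^X_{p,d}=R_d(a)$, where
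\begin{multline*}
R_d(x)=\frac1{(2x)_{2d_1-d_2}(a+2b-x)_{2d_2-d_1}}\sum_{0\le2i\le d_2}\frac1{i!\,(a+b)_i}\\
\times\frac{(2x)_{2d_1-2i}}{(x-a)_{d_1-2i}(x)_{d_1-i}(x+a)_{d_1}}\cdot
\frac{(2b)_{2d_2-2i}}{(d_2-2i)!\,(b)_{d_2-i}(2b)_{d_2}}.
\end{multline*}
Formula \eqref{step2_e}, with $\chi=-a$ and $F\cong\P^2$, gives $J^X_{p',d}=R_d(0)$. Indeed, the relevant coefficients of $g_p$ and $g_{p'}$ then have leading terms $2aC$ and $aC$ with the same $C$, while $e(T_pF)=2a^2$ and $e(T_{p'}F)=-a^2$. So all twelve restrictions of the series entering \eqref{bY_e} are known in closed form.
\end{eg}

\section{Proofs}\label{pfs_sec}

\subsection{Outline}\label{outline_sec}

For $\xi\in\Xi_p$, the number $J^X_{p,d}(\xi,1)$ is essentially the virtual volume of a space of sections of an $X$-bundle over $\P^1$ through the general point $x_0$ (Section~\ref{based_sec}). Such sections are unobstructed, so bubbles contribute only a change of variables (Section~\ref{vir_sec}). We compute the actual volume by degenerating $X$ to a cone over $Z$ (Section~\ref{degen_sec}). Shift operators then carry the answer to the other fixed points (Section~\ref{shift_sec}).

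Several of the ideas come from earlier work. Graph spaces are Givental's \cite{Gi1}, and Braverman \cite{Bra} interpreted $J^Z$ as a volume of based quasimaps. The degeneration is the horospherical contraction \cite{Pv}. The regluing in Section~\ref{reglue_sec} is a form of the factorization of Zastava spaces \cite{FM}, studied for spherical varieties in \cite{SW}. The shape of the change of variables in Proposition~\ref{vir_prp} is known for toric manifolds \cite{CLLT}. The last step, in Section~\ref{two_sec}, is the Birkhoff factorization of \cite{CG,Po}.

\subsection{Based sections and their volumes}\label{based_sec}

Until the end of Section~\ref{degen_sec}, either $p$ is extremal and $\xi\in\Xi_p$, or $\xi=0$ and $p=x_0$. In the second case all pairings with $\xi$ are zero and $J^X_{p,d}(\xi,1)$ means $N_d^X$. Put $n_D(d)=\lr{u_D(p),\xi}+D\cdot d$.

Let $X_\xi\to\P^1$ be the bundle glued from $X\times\C$ and $X\times(\P^1-0)$ by $(x,\ze)\sim(\ze^{-\xi}x,\ze)$. The group $\C^*$ acts by $(x,\ze)\mapsto(t^\xi x,t\ze)$ in the first chart, and trivially on the fiber over $\infty$. A \textsf{based section} is a map $f\colon\C\to X$ with $\ze^{-\xi}f(\ze)\to x_0$ as $\ze\to\infty$.

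The section $\sigma(\ze)=\ze^\xi x_0$ is based. For $\xi\in\Xi_p$, the attracting cell of $p$ is open, $B$-stable, and $T$-isomorphic to $T_pX$. It therefore contains $x_0$. So $\sigma(0)=p$, and $\sigma$ meets $D$ with multiplicity $\lr{u_D(p),\xi}$.

Let $\cG_d$ be the stack of genus~0 stable maps to $X_\xi$ of class $[\sigma]+d$ that have no component over $\infty$ and pass through $x_0$ there. Each consists of a based section with bubbles attached. Let $\cM_d\subset\cG_d$ be the locus without bubbles. The virtual dimension of $\cG_d$ is $v_d=c_1(d)+\sum_w\lr{w,\xi}$.

\begin{lmm}\label{dim_lmm}
If $\cM_d$ is non-empty, it is smooth of pure dimension
\begin{equation}\label{v_e}
v_d=\sum_Dm_Dn_D(d)+\sum_{\alpha\in\fu}\lr{\alpha,\xi}.
\end{equation}
A general member of each component meets $\bigcup_{D\in\cD}D$ transversally at smooth points, and leaves $Gx_0$ only along boundary divisors.
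\end{lmm}

\begin{proof}
Twisting $\fr$ by $\xi$ gives the nef bundle $\fr_\xi=\bigoplus_{\alpha\in\fu}\cO(\lr{\alpha,\xi})\oplus(\mathfrak a\otimes\cO)$. Its map to the normal bundle $N_f$ of a based section is generically an isomorphism. So $H^1(N_f(-\infty))=0$, and $\cM_d$ is smooth of dimension $\deg N_f=v_d$. Formula \eqref{v_e} follows from (F3).

Choose a $B$-equivariant resolution $X'\to X$, an isomorphism over $X^\circ$, such that $\partial=X'-X^\circ$ has simple normal crossings and the preimage of $X-Gx_0$ is a divisor. The effective divisor $R=K_{X'/X}$ contains every exceptional divisor. Lift $f$ to $f'$. The bundle $\fr_\xi$ also maps to the pull-back of the twisted logarithmic tangent bundle of $(X',\partial)$. This pull-back is therefore nef, of degree $v_d-R\cdot f'-\partial\cdot f'$. This degree bounds the dimension of the space of based sections with given contact points and contact orders. Letting the points move adds $|f'^{-1}(\partial)|$ dimensions. The total is $v_d$ only if $f'$ misses $R$ and is transverse to $\partial$.
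\end{proof}

By a \textsf{cone} we mean an affine variety with a $\C^*$-action contracting it to a vertex $0$. The \textsf{volume} of an equivariant $k$-dimensional Chow class $\gamma$ on a cone is defined by $\gamma=\vol(\gamma)\h^{-k}[0]$ in the localized Chow group. An equivariant map of cones with $0$ as the only preimage of $0$ is finite, and its push-forward preserves volume. Volume is multiplicative in products and constant under specialization. The monic polynomials of degree $k$ form a cone of volume $1/k!$.

Fix a very ample divisor $L=\sum l_DD$ with all $l_D>0$. Let $V=H^0(X,L)^*$ and let $\hat x\in V$ lie over $x_0$. Represent a point of $\cG_d$ by the polynomial lift of its main section, multiplied by $(\ze-w)^{L\cdot\theta}$ for each bubble of class $\theta$ over a point $w\in\C$. This defines a proper equivariant morphism \cite[Section~11]{Gi1}
$$\varphi\colon\cG_d\to\cN_d=\{y\in V[\ze]:\ \ze^{-l}\ze^{-\xi}y(\ze)\to\hat x\text{ as }\ze\to\infty\},$$
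where $l$ is determined by $d$. The affine space $\cN_d$ is a cone.

\begin{lmm}\label{loc_lmm}
$\vol(\varphi_*[\cG_d]^{\vir})=J^X_{p,d}(\xi,1)\big/\prod_{w\in T_pX}\lr{w,\xi}!$.
\end{lmm}

\begin{proof}
A fixed point of $\cG_d$ is $\sigma$ with a bubble over $0$, or $\sigma$ alone if $d=0$. For $d\ne0$, the fixed locus thus lies in $\ev^{-1}(p)\subset\M_{0,1}(X,d)$, on which $\C^*$ acts through $\xi$. The virtual tangent complex of $\cG_d$ exceeds that of $\ev^{-1}(p)$ by three terms. The first is $H^0(N_\sigma(-\infty))$, which has weights $1,\dots,\lr{w,\xi}$ for each $w\in T_pX$. The others move and smooth the node, and have Euler classes $\h$ and $\h-\psi$. The weight of $-\psi$ on a fixed component is non-negative, so none of the three has a fixed part. The claim follows from \cite{GP}. For $d=0$ only the first term occurs.
\end{proof}

We next introduce finer coordinates. For $x\in X^\circ$, let $\hat x_D\in V_D$ be the functional $s\mapsto(s/s_D)(x)$. Denote by $*$ the action of $T$ on $V_D$, twisted by a character so that $e_D$ is fixed. The map $x\mapsto\hat x_D$ is equivariant for $U$ and for this action of $T$. For $z\in(\C^*)^\cD$, put $z^\rho=\prod z_D^{\rho_D}\in A$. Fix a regular dominant cocharacter $\varrho$ and define
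$$\Theta\colon\C\times U\times(\C^*)^\cD\to\C\times\prod_DV_D,\qquad
\Theta(t,u,z)=\Big(t,\big(z_D\,u\,(t^\varrho z^\rho*\hat x_{0,D})\big)_D\Big).$$
At $t=0$ the components are $z_Due_D$. Let $\cX^\circ$ be the image of $\Theta$ and $\cX$ its closure.

By (F1), the locus in $\prod V_D$ where all $s_D\ne0$ has a $U$-equivariant map to $U$. Hence $\Theta$ is a closed embedding into this locus, and $\cX^\circ$ is open in $\cX$. The fiber of $\cX^\circ$ over $t=1$ is the universal torsor of $X$ restricted to $X^\circ$, so its closure is $G$-stable. The other fibers over $t\neq0$ differ from it by rescaling the $V_D$. Thus $\cX$ is $G$-stable and $G\cX^\circ\to\C$ is smooth. The fibers over $t\ne0$ are universal torsors restricted to $Gx_0$. The fiber over $0$ is a $(\C^*)^\cD$-bundle over $Z$.

For $f\in\cM_d$, let $z_D(\ze)$ be the monic equation of $f^*D$; it has degree $n_D(d)$. Comparing divisors and leading terms gives $a(f)=z^\rho$. The vectors $y_D=z_D\hat f_D$ are polynomials in $\ze$, and $(1,y)=\Theta(1,u(f),z)$. They satisfy $\ze^{-n_D}\,\ze^{-\xi}*y_D\to\hat x_{0,D}$. The tuples of polynomials with these limits form a cone. Let $\ov\cM_d$ be the closure of $\cM_d$ in it.

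\begin{lmm}\label{finite_lmm}
The map $\varphi|_{\cM_d}$ extends to a finite morphism $\ov\cM_d\to\cN_d$.
\end{lmm}

\begin{proof}
The space $H^0(X,L)$ is spanned by $G$-translates of $B$-eigenvectors, and these eigenvectors are monomials in the $s_D$. So $\varphi$ is polynomial in the $y_D$ and extends. If $y$ is mapped to the vertex, then $\prod z_D^{l_D}$ is a power of $\ze$, so $z_D=\ze^{n_D}$ for all $D$. For $\ze\ne0$, the point $y(\ze)$ then lies in the torsor over $X^\circ$, and its image in $X$ is $\sigma(\ze)$. Thus $y$ is the vertex.
\end{proof}

\subsection{Regluing along discs}\label{reglue_sec}

\begin{lmm}\label{reglue_lmm}
Let $\Delta_i\subset\C$ be finitely many disjoint closed discs, and let $\gamma_i$ be holomorphic $U$-valued maps defined near $\partial\Delta_i$. There is a unique holomorphic $U$-valued map $b$ on the exterior of the discs in $\P^1$ such that $b(\infty)=1$ and each $b\gamma_i$ extends holomorphically over $\Delta_i$. It depends holomorphically on parameters.
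\end{lmm}

\begin{proof}
For $U=\C$, take a Cauchy integral. In general, use induction along a central series of $U$. The ratio of two solutions is holomorphic on $\P^1$, hence equal to $1$.
\end{proof}

Let $\cO$ denote the ring of holomorphic germs at $0\in\C$.

\begin{lmm}\label{arcs_lmm}
Suppose $m_D=1$. Consider the arcs $\gamma\in X(\cO)$ that meet $D$ transversally at $0$ and meet no other member of $\cD$. Those with $a(\gamma)=\ze^{\rho_D}$ form exactly $c_D$ orbits under $U(\cO)$.
\end{lmm}

\begin{proof}
If $D$ is a boundary divisor, $u(\gamma)$ is holomorphic by (F1), and there is one orbit.

Let $D$ be a color and $x=\gamma(0)$. The determinant of $\fr\to\gamma^*TX$ has a simple zero. So the stabilizer of $x$ in $\fr$ is a line, and it acts non-trivially on the normal line to $D$. Hence $Bx$ is dense in $D$, and $\fu\to T_xX$ is injective. Let $U_B$ be the unipotent radical of $B$. On $X^\circ$, its vector fields lie in the subbundle spanned by $\fu$, so the same holds near $x$. Therefore $U_B(\cO)$ and $U(\cO)$ have the same orbits on our arcs.

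By (F2), the arcs lie in $P_\alpha/S$. We use the isomorphism of quotient stacks $B\backslash(P_\alpha/S)\cong\P^1/S$. Choose a coordinate on $\P^1$ in which $S$ acts through the maps $\ze\mapsto c\ze$, together with the maps $\ze\mapsto c/\ze$ in type $2a$. Let $K\subset S$ be the kernel of this action. Our arcs correspond to unramified arcs at $0\in\P^1$. These form one $S(\cO)$-orbit, with stabilizer $K(\cO)$. The stabilizer in $S$ of a general point of $\P^1$ contains $K$ with index $c_D$.

The stabilizer in $B$ of a point of $X^\circ$ projects onto $T_0$ with connected kernel. So the image $T_1$ of $K$ in $T$ has index $c_D$ in $T_0$. The $U_B(\cO)$-orbits of arcs are parametrized by $T(\cO)/T_1(\cO)$. Prescribing $a(\gamma)$ prescribes the image in $T(\cO)/T_0(\cO)$, which leaves $c_D$ orbits.
\end{proof}

\subsection{The contribution of bubbles}\label{vir_sec}

\begin{prp}\label{vir_prp}
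Suppose $c_1(X)$ is nef. For each boundary divisor $D$ there is a series $\delta_D=\sum\delta_D(\theta)Q^\theta$, summed over $\theta\ne0$ with $c_1(\theta)=0$ and independent of $p$ and $\xi$, such that
$$\sum_dQ^d\vol(\varphi_*[\cG_d]^{\vir})=\sum_dQ^d\vol(\ov\cM_d)\prod_{D\textnormal{ boundary}}(1+\delta_D)^{n_D(d)}.$$
\end{prp}

\begin{proof}
A point of $\varphi(\cG_d)$ is determined by a main section $f_0\in\cM_{d_0}$ and by the classes $\theta_i$ and positions $w_i$ of the bubbles. We have $v_{d_0}=v_d-\sum c_1(\theta_i)$. If $f_0(w_i)\in Gx_0$, the bubble contains a free rational curve, so $c_1(\theta_i)\ge2$. Otherwise $f_0$ determines $w_i$ up to finitely many choices. Hence $\dim\varphi(\cG_d)\le v_d$, and $\varphi_*[\cG_d]^{\vir}$ is a combination of the components of dimension $v_d$. At a general point of such a component, $f_0$ is general, all $c_1(\theta_i)$ vanish, and the bubbles sit at transverse intersections of $f_0$ with boundary divisors.

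We show that the multiplicity is a product of local numbers. Take disjoint discs $\Delta_i$ around all the points where $f_0$ leaves $X^\circ$, and fix the class $\theta_i$, possibly zero, in each. A nearby stable map is given outside the discs by $u(\ze)a(\ze)x_0$. Call an $A$-valued map \textsf{monic} for $\Delta_i$ if it is holomorphic on $\C-\Delta_i$ and asymptotic to a cocharacter $\ze^\nu$ at $\infty$. Taking logarithms and Cauchy integrals, we factor $a=\prod a_i$ uniquely into monic maps.

Over $\Delta_i$, act on the stable map by the inverse of a holomorphic lift of $\prod_{j\ne i}a_j$ to $T$. The lift can be chosen to vary holomorphically in the neighborhood under consideration. The result is a stable map over $\Delta_i$ with $A$-component $a_i$. Let $\cH_i$ be the analytic germ of the stack of such maps with monic $A$-component, modulo holomorphic maps $\Delta_i\to U$.

Conversely, points of the $\cH_i$ determine $a=\prod a_i$. Acting by the lifts gives pieces with boundary values $u_iax_0$. Lemma~\ref{reglue_lmm} with $\gamma_i=u_i^{-1}$ glues them to a based stable section. The gluing is unique up to the group
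$$U_\xi=\{u\in U(\C[\ze]):\ze^{-\xi}u\ze^\xi\to1\text{ as }\ze\to\infty\}.$$
Both constructions work over arbitrary analytic bases. Near the chosen part of the fiber of $\varphi$, they give
\begin{equation}\label{factor_e}
\cG_d\cong U_\xi\times\prod_i\cH_i.
\end{equation}

The virtual tangent complex of $\cG_d$ at $f\colon C\to X_\xi$ is the derived cohomology of the normal complex of $f$, twisted by $-\infty$. The map from $\fr_\xi$ to the normal complex is a quasi-isomorphism outside compact subsets of the open discs. Moreover, $R\Gamma(\fr_\xi(-\infty))=\operatorname{Lie}U_\xi$. Modulo this space, the virtual tangent complex is therefore a direct sum with one summand for each disc. Since $UT$ normalizes $\fr$, the $i$-th summand is unchanged by maps $\Delta_i\to UT$. It is the deformation-obstruction complex of $\cH_i$. So \eqref{factor_e} respects the obstruction theories, and the virtual class is an exterior product \cite{BF,Si}.

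If $\theta_i=0$, the $i$-th summand is the space of sections of a torsion sheaf, and $\cH_i$ is unobstructed. Suppose $\theta_i\ne0$ is attached at the boundary divisor $D$. By Lemma~\ref{arcs_lmm}, the main part of the $i$-th piece is equivalent to $(\ze-w_i)^{\rho_D}x_0$. Thus $\cH_i$ depends, up to translation, only on $D$ and $\theta_i$. Our general point lies on only one component of $\varphi(\cG_d)$. So all points of $\cH_i$ have this form, and $\cH_i$ is proper over the position $w_i$. Let $\delta_D(\theta_i)$ be the degree of its virtual class over this position. Put $\delta_D(\theta)=0$ for types that never occur. The multiplicity is the product of these numbers over the bubbles.

Finally, ordering the roots $w_i$ of the $z_D$ for all boundary $D$ gives a finite cover of $\ov\cM_{d_0}$ of degree $\prod n_D(d_0)!$. Assign a class $\theta_i$, possibly zero, to each root. By Lemma~\ref{finite_lmm}, multiplication by $\prod(\ze-w_i)^{L\cdot\theta_i}$ gives a finite map from this cover to $\cN_d$. The class $\varphi_*[\cG_d]^{\vir}$ is the sum of the push-forwards, weighted by the multiplicities and divided by $\prod n_D(d_0)!$. On taking volumes and summing over the assignments, each root of $z_D$ contributes a factor $1+\delta_D$.
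\end{proof}

\subsection{Degeneration to the flag manifold}\label{degen_sec}

Let $\ov\cM^Z_\beta$ be the analogue of $\ov\cM_d$ for $Z$, with the same $\xi$ and with $x_0=o$.

\begin{prp}\label{degen_prp}
With $k_D=n_D(d)-\omega_D\cdot\beta$,
$$\vol(\ov\cM_d)=\sum_\beta\vol(\ov\cM^Z_\beta)\prod_D\frac{c_D^{k_D}}{k_D!}.$$
\end{prp}

\begin{proof}
Both sides vanish if some $n_D(d)<0$, so assume otherwise. Let $\cT$ be the closure of $\{(t,t^\varrho*y):t\ne0,\ y\in\cM_d\}$. It is a family of cones, so $\vol(\ov\cM_d)$ is the volume of the cycle $[\cT_0]$.

For $y\in\cT_0$, each $z_D=s_D(y_D)$ is monic, and $y(\ze)$ lies in $\cX^\circ$ for general $\ze$. So $y_D=z_Due_D$ for a rational map $u$ to $U$, and $\phi=u\cdot o$ is a based section for $Z$, say of degree $\beta$. We can write $y_D=r_D\phi_D$, where $\phi_D$ is the normalized polynomial lift of $\phi$ to $V_D$ and $r_D$ is monic of degree $k_D$. Let $C_\beta$ be the set of all tuples of this form. By \eqref{c1Z_e} and \eqref{v_e}, its dimension is
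$$\sum_Dk_D+\sum_Dm_D\,\omega_D\cdot\beta+\sum_{\alpha\in\fu}\lr{\alpha,\xi}=v_d-\sum_D(m_D-1)k_D.$$
So $C_\beta$ contributes only if $k_D=0$ for all colors of type $b$. The multiplication map from $\ov\cM^Z_\beta\times\{(r_D)\}$ to $\ov C_\beta$ is birational. It is finite by the argument of Lemma~\ref{finite_lmm}, since $\sum\omega_D$ is ample. Hence $\vol(\ov C_\beta)=\vol(\ov\cM^Z_\beta)/\prod k_D!$.

It remains to show that each component of such a $C_\beta$ has multiplicity $\prod c_D^{k_D}$ in $[\cT_0]$. Let $y$ be a general point of it. The roots $w_i$ of $\prod r_D$ are simple, and $u$ is holomorphic at them. Surround them by small discs $\Delta_i$ containing no other root of $\prod z_D$.

Let $\cS$ be the space of triples $(t,u,z)$ near that of $y$, with the same behavior at $\infty$, such that $u$ and $z$ are holomorphic inside the discs and $\Theta(t,u,z)$ is holomorphic outside them. These are sections of a smooth family over $\P^1$, glued from $\C\times U\times\C^\cD$ over the discs and $G\cX^\circ$ elsewhere. At $t=0$, the normal bundle of the given section is an extension of $N_\phi$ by $\bigoplus\cO(k_D)$. It is nef, so its twist by $-\infty$ has no $H^1$. Therefore $\cS$ is a manifold, $t$ is a submersion on it, and $\cS_0$ is a neighborhood of $y$ in $C_\beta$.

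For each root $w_i$ of $r_D$, choose one of the $c_D$ orbits in Lemma~\ref{arcs_lmm}, represented by an arc $u_i(\ze)\ze^{\rho_D}x_0$. For $(t,u,z)\in\cS$, let $w_i$ now denote the root of $z_D$ in $\Delta_i$. On $\Delta_i$, lift $z^\rho(\ze-w_i)^{-\rho_D}$ to a holomorphic map $\epsilon_i$ to $T$, and put
$$\tilde u_i=t^\varrho\epsilon_i\,u_i(\ze-w_i)\,\epsilon_i^{-1}t^{-\varrho}.$$
This is holomorphic in $t$ and equals $1$ at $t=0$. Let $b$ be given by Lemma~\ref{reglue_lmm} for $\gamma_i=u\tilde u_i^{-1}$, and send $(t,u,z)$ to $\Theta(t,bu,z)$.

For $t\ne0$, the image lies in $t^\varrho*\cM_d$. Inside $\Delta_i$, it comes from an arc transverse to $D$ by the choice of $u_i$. Outside the discs, it takes values in $G\cX^\circ$. The condition at $\infty$ is preserved because $b(\infty)=1$ and $\xi$ is dominant. For $t=0$, we have $b=1$ and the map is the identity of $\cS_0$.

We obtain $\prod c_D^{k_D}$ local embeddings $\cS\to\cT$. For $t\ne0$, their images are disjoint, since the arcs lie in different orbits. They also cover all points $\Theta(t,u',z)$ of $t^\varrho*\cM_d$ near $y$. Indeed, the arcs of such a point at the $w_i$ lie in the orbits listed, and Lemma~\ref{reglue_lmm} with $\gamma_i=u'$ produces its preimage in $\cS$. So $\cT$ has exactly $\prod c_D^{k_D}$ branches at $y$, each smooth over $t$.
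\end{proof}

\begin{proof}[Proof of Theorem~\ref{period_thm} and of \textnormal{(Y1)} in Theorem~\ref{one_thm}]
The manifold $Z$ has no boundary divisors. So Lemma~\ref{loc_lmm} and Proposition~\ref{vir_prp} for $Z$ give
$$\vol(\ov\cM^Z_\beta)=J_\beta(\xi,1)\Big/\prod_{\alpha\in\fu}\lr{\alpha,\xi}!.$$
For $X$, define an invertible change of variables and a class $\tau_0$ by
$$q^d=Q^d\prod_D(1+\delta_D)^{D\cdot d},\qquad\tau_0=-\sum_D\log(1+\delta_D)\,[D].$$
Then $Q=qe^{\tau_0}$. By Lemma~\ref{loc_lmm} and Proposition~\ref{vir_prp},
$$\cY_{p,d}(\xi,1)=\vol(\ov\cM_d)\prod_{w\in T_pX}\lr{w,\xi}!.$$
Proposition~\ref{degen_prp} now gives (Y1). If $X$ is Fano, all $\delta_D$ vanish, and the case $\xi=0$ is Theorem~\ref{period_thm}.
\end{proof}

\subsection{The remaining fixed points}\label{shift_sec}

\begin{proof}[Proof of \textnormal{(Y2)} in Theorem~\ref{one_thm}]
Up to an overall monomial, \eqref{g_e} is Iritani's shift operator for the cocharacter $-\xi$. By \cite[Theorem~3.14]{Ir}, it takes $J^X$ to the value of the fundamental solution on a series of non-localized equivariant classes. So, for $J^X$ in place of $\cY$, the $g_p$ are the restrictions of one series $g$ with coefficients in $H^*_T(X)((\h^{-1}))$. Passing to $\cY$ multiplies $g$ by $e^{\lr{\tau_0(p_0),\xi}+\tau_0/\h}$ and preserves this property.

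A class equivariant under $\ker\chi$ has the same restriction to all points of $F$. By localization, the sum in (Y2) is $\int_Fg$. Finally, a rational function whose expansion in $\h^{-1}$ has polynomial coefficients has no pole along $\chi=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propagate_prp}]
Condition (Y1) determines $\cY$ at an extremal point. Any two fixed points are joined by a chain of invariant curves. So it suffices to compute $\cY$ on all of $F^T$ from one component $\cY_{p'}$, $p'\in F^T$, with $F$ as in (Y2).

Take $\xi$ with $m=\lr{\chi,\xi}>0$, and put $\Gamma_p=\prod_w(w)_{\lr{w,\xi}}$. The weights of $T_pF$ are multiples of $\chi$; suppose $i_p^+$ of them are positive and $i_p^-$ negative. Then $\Gamma_p$ has a pole of order exactly $i_p^-$ along $\chi=0$. For the unique point with $i_p^-=0$, (Y2) gives
\begin{equation}\label{step1_e}
\cY_p(\la+\h\xi,\h,q)\big|_{\chi=0}=q^{-\sigma_p}\,\Gamma_p\,g_{p'}\big|_{\chi=0}.
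\end{equation}
This computes $\cY_p$ on the hyperplanes $\chi=m\h$, whose union is Zariski dense. Replacing $\chi$ by $-\chi$, we also obtain $\cY$ at the unique point with $i_p^+=0$.

Let $H$ be ample and separate the fixed points. Order $F^T$ by declaring $p''<p$ if $H(p)-H(p'')$ is a positive multiple of $\chi$. Suppose $i_p^+>0$ and $\cY$ is known at all $p''<p$. Fix $d$ and take $m$ large. For $p''>p$, the class $d+\sigma_p-\sigma_{p''}$ has negative $H$-degree, so $g_{p''}$ has no term $q^{d+\sigma_p}$. The product $\Gamma_pe(T_pF)$ vanishes along $\chi=0$. Multiplying the sum in (Y2) by it gives
\begin{equation}\label{step2_e}
\cY_{p,d}(\la+\h\xi,\h)\big|_{\chi=0}
=-\bigg(\Gamma_p\,e(T_pF)\sum_{p''<p}\frac{[q^{d+\sigma_p}]\,g_{p''}}{e(T_{p''}F)}\bigg)\bigg|_{\chi=0},
\end{equation}
where the brackets denote a coefficient. As $m$ varies, this determines $\cY_{p,d}$.
\end{proof}

\subsection{The two-point function}\label{two_sec}

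\begin{proof}[Proof of Theorem~\ref{two_thm}]
For $\eta\in\mathbb H$, let
$$S_\eta(\h,Q)=\eta+\frac{e(E^-)}{e(E^+)}\sum_{d\ne0}Q^d\ev_{1*}\bigg[\frac{e(\cV_E)\ev_2^*\eta}{\h-\psi_1}\bigg],$$
where $\ev_{1*}$ is the virtual push-forward from $\M_{0,2}(X,d)$. Let $\partial_H$ multiply the degree $d$ monomial by $H\cdot d$. We use three known facts, which hold equivariantly for every smooth projective variety.
\begin{enumerate}
\item[(a)] Identity \eqref{two_e} holds with $S_{1_p}(\h,Q)$ in place of $\cZ_p(\h)$ \cite[Section~6]{Gi1}.
\item[(b)] $(H+\h\partial_H)S_\eta=S_{H\star\eta}$ for every divisor class $H$, where $\star$ is the twisted quantum product \cite[Section~6]{Gi1}.
\item[(c)] If $\nu_E\ge0$, then $\sum Q^dJ^X_dE_d=I\,e^{\tau_1/\h}S_1(\h,Qe^{\tau_1})$ for a scalar series $I$ and a series $\tau_1$ of classes of degree at most~2. This is the quantum Lefschetz theorem \cite{CG,CCIT}.
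\end{enumerate}
If $\theta\in\Lambda$ and $c_1(\theta)=0$, then $\nu_E\ge0$ forces all $L_i^\pm\cdot\theta=0$. So the change of variables in Theorem~\ref{one_thm} commutes with inserting the factors $E_d$. By (c),
$$\cY^E=I_0\,e^{\tau/\h}S_1(\h,qe^\tau).$$

Let $\mathcal R$ be the $\K[\h][[\Lambda]]$-span of the series $e^{\tau/\h}S_\eta(\h,qe^\tau)$. Each of them is $\eta+O(\h^{-1})$. Looking at the lowest term in $q$ shows that $\Pi$ is injective on $\mathcal R$. By the chain rule and (b), applied to $H+\partial_H\tau$, the module $\mathcal R$ is stable under $H+\h\partial_H$ in the variables $q$. By \eqref{bY_e},
$$(1+\bY)1_p=\prod_{p'\ne p}\frac{H+\h\partial_H-H(p')}{H(p)-H(p')}\ \cY^E\in\mathcal R.$$
Hence $(1+\bY)\sum_m(-\Pi\bY)^m1_p$ lies in $\mathcal R$, and its image under $\Pi$ is $1_p$. It therefore equals $e^{\tau/\h}S_{1_p}(\h,qe^\tau)$. Thus $\cZ_p=S_{1_p}$, and the theorem follows from (a).
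\end{proof}

\end{document}
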